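\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\hil}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\V}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\w}{\mathfrak w}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\as}{\mathrm{as}}
\newcommand{\Out}{\Omega^{\mathrm{out}}}
\newcommand{\D}{\mathbf D}
\newcommand{\la}{\langle}
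\newcommand{\ra}{\rangle}
\newcommand{\hf}{\tfrac12}

\begin{document}
\title{Asymptotic completeness for any number of infraparticles\\ in the massless Nelson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ electrons which repel each other by the Coulomb force and are coupled to a massless scalar field without infrared regularization. We prove asymptotic completeness for every $N$, at weak coupling and at energies for which the electrons move at less than a third of the speed of light. Each such state is a scattering state of $N$ infraparticles and photons. The asymptotic field is in the coherent representation fixed by the final velocities, the wave operator is given by a formula of Faddeev--Kulish type, and the scattering matrix is unitary.
\end{abstract}

\noindent{\small{\bf Keywords:} infraparticles, asymptotic completeness, Nelson model, Coulomb scattering.}

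\section{Introduction}

A quantum field theory is asymptotically complete if each of its states resolves into particles at large times. This has been proved in several models whose particles have sharp masses \cite{DG99,FGS04,Le08,DGK15,DM15}. Electrically charged particles are not of this kind. They are infraparticles, inseparable from infinitely many soft photons \cite{Sch63,Bu86}. Dybalski and Tanimoto \cite{DT11} drew attention to the lack of any completeness result in this situation. Using the particle weights of \cite{BPS91}, they proved a weak form of completeness for chiral and completely rational conformal theories in two dimensions. Here we prove completeness in the full sense for a model in three space dimensions in which arbitrarily many infraparticles collide and radiate.

The model is Nelson's massless model, supplemented by a Coulomb repulsion. Its infrared structure was analysed by Fr\"ohlich \cite{Fr73}. Scattering states of one electron were constructed by Pizzo \cite{Pi03,Pi05} and, more explicitly, by Beaud, Dybalski and Graf \cite{BDG21}; see \cite{CFP10} for non-relativistic QED. Dybalski and Pizzo added an infrared-regular second particle \cite{DP19}. For several electrons a formula in the spirit of Faddeev and Kulish \cite{FK70} was proposed in \cite{Dy17}, while \cite{DP19,BDG21} describe the construction of the scattering states as open. The closest completeness theorem is that of Fr\"ohlich, Griesemer and Schlein \cite{FGS04}, which concerns one electron and needs an infrared cut-off. Without such a cut-off, the results \cite{DGK15,FS14} concern confined systems, which have no infraparticles. Our theorem does need weak coupling, an ultraviolet cut-off and a bound on the energy, and the repulsion serves to exclude bound clusters.

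The proof rests on one observable, the energy $G(t)$ in the frame which expands with velocity $x/t$. Outgoing radiation and freely receding dressed electrons contribute almost nothing to it. The operator $tG(t)$ would be conserved in a scale invariant theory. We show that, after a local correction, it is almost non-increasing. Hence $G(t)$ decays almost like $1/t$. This one estimate shows that the electrons separate, that they relax to their ground states, and that few soft photons are present besides their clouds.

The observable is a relative of the pseudo-conformal law \cite{GV79} and of the dilation estimates for repulsive potentials \cite{La71}. The correction is a photon version of Graf's vector field \cite{Gr90}. We split the field as in \cite{DG99}, use a position dependent cloud as in \cite{BDG21}, and conclude in the manner of Enss \cite{En78}.

Section~\ref{s:model} states the result. Section~\ref{s:one} treats one electron with an infrared cut-off. In Section~\ref{s:G} we analyse $G(t)$ at a fixed time, and in Section~\ref{s:prop} we prove its decay. Section~\ref{s:scat} constructs the scattering states and shows that they are complete. Two standard estimates are deferred to the Appendix.

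\section{The model and its asymptotic dynamics}\label{s:model}

Let $\F$ be the symmetric Fock space over $\h=L^2(\R^3_k)$, with vacuum $\Omega$. We write $\om=|k|$, $y=i\nabla_k$, $h_x=e^{-ik\cdot x}h$, $\phi(h)=a^*(h)+a(h)$, $W(h)=e^{a^*(h)-a(h)}$, $H_f=\dG(\om)$, $P_f=\dG(k)$ and $A\circ B=\hf(AB+BA)$. On $\hil=L^2(\R^{3N}_X)\otimes\F$, $X=(x_1,\dots,x_N)$, we set
\begin{equation}
H=\sum_i\hf p_i^2+V(X)+H_f+\sum_i\phi(v_{x_i}),\qquad V(X)=\sum_{i<j}\frac{\alpha}{|x_i-x_j|},\qquad v=\frac{g\varrho(\om)}{\sqrt{2\om}} .
\end{equation}
Here $\alpha>0$, and $\varrho$ is a smooth approximate characteristic function of $[0,1)$, equal to one on a slightly smaller interval, as in \cite{BDG21}. The operator $H$ is self-adjoint on $D(\sum p_i^2+H_f)$.

For $N=1$ the total momentum $P=p+P_f$ reduces $H$ to $H(P)=\hf(P-P_f)^2+H_f+\phi(v)$. Let $E(P)$ be the bottom of its spectrum. We use the following result of Abdesselam and Hasler (\cite{AH12}, see \cite[Section 2]{BDG21}): \emph{$E$ is jointly real analytic in $(P,g)$ for $|P|<1/3$ and small $|g|$.} Since $E$ is even in $g$, we have $E(P)=\hf P^2+O(g^2)$ together with all derivatives, on compact sets. So $\nabla E$ has a smooth inverse $q(u)$, and $L(u)=u\cdot q(u)-E(q(u))$ satisfies $\nabla L=q$. The bound $H(P)\ge\hf(P-P_f)^2+(1-|g|)H_f-C|g|$ shows that $-L(u)$ is the infimum of $H-u\cdot P$ over all $P$.

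We fix $\Sigma>0$ and speeds with $\sqrt{2\Sigma}<\beta_0<\beta<\beta_1<\beta_2<1/3$. An electron of velocity $u$ carries the cloud
\[
f_u=v/\om_u,\qquad \om_u=\om-k\cdot u,
\]
which is not square integrable. The asymptotic Hilbert space is $\hil_\as=L^2(\mathcal B^N)\otimes\F$, where $\mathcal B=q(\{|u|<\beta\})$. On it we put $u_i=\nabla E(p_i)$, $f=\sum_if_{u_i}$ and
\begin{align}
H_\as&=\sum_iE(p_i)+\int dk\,\om\,(a(k)+f(k))^*(a(k)+f(k)),\\
S_t&=t\sum_iE(p_i)+\gamma(u)\log t,\qquad
\gamma(u)=\sum_{i<j}\Big(\frac{\alpha}{|u_i-u_j|}-\frac{2\pi^2g^2}{\sqrt{|u_i-u_j|^2-|u_i\times u_j|^2}}\Big).
\end{align}
With $\xi_i=x_i/t$, the asymptotic dynamics is
\begin{equation}
U_\as(t)=W_t(X)\,e^{-itH_f}e^{-iS_t},\qquad W_t(X)=W\Big(\sum_if_{\xi_i}\,(e^{-it\om}-e^{-ik\cdot x_i})\Big),
\end{equation}
where we set $W_t(X)=1$ if some $|\xi_i|>1/3$.

\begin{theorem}\label{main}
Let $N\ge1$, $\alpha>0$ and $0<\Sigma<1/18$. For all sufficiently small $g\neq0$ there is an isometry $\Out:\hil_\as\to\hil$ with the following properties.
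\begin{enumerate}
\item[(a)] $e^{-itH}\Out=\Out e^{-itH_\as}$.
\item[(b)] For bounded continuous $\varphi$ and for $h\in C_0^\infty(\R^3\setminus\{0\})$, strongly as $t\to\infty$,
\[
e^{itH}\varphi(X/t)e^{-itH}\Out\to\Out\varphi(u),\qquad
e^{itH}W(e^{-it\om}h)e^{-itH}\Out\to\Out\, W(h)e^{-2i\,\mathrm{Im}\la h,f\ra}.
\]
\item[(c)] There is a H\"older continuous function $z$ with $\hf\le z\le1$ such that $U_\as(t)^*e^{-itH}\Out$ converges weakly to $\prod_iz(u_i)$.
\item[(d)] (Asymptotic completeness.) The range of $\Out$ contains $1(H<\Sigma)\hil$.
\end{enumerate}
\end{theorem}

Time reversal gives $\Omega^{\rm in}$, and by (a) and (d) the scattering matrix $\Omega^{{\rm out}*}\Omega^{\rm in}$ is unitary on $1(H_\as<\Sigma)\hil_\as$. By (b) and (d), every state of energy below $\Sigma$ has asymptotic velocities. Their joint distribution is absolutely continuous, and the state contains only finitely many photons besides the corresponding cloud. The factor $z$ in (c) is a wave function renormalization.

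\medskip\noindent{\bf Conventions.} Constants $c,C$ are uniform for small $g$. The exponent $\de>0$ may decrease from line to line. A \emph{symbol of order $n$} is a function $s(k)$, possibly vector or operator valued, with $\|\partial^js\|\le C_j\om^{n-|j|}$. ``IMS'' refers to the identity $\la\chi\psi,T\chi\psi\ra=\mathrm{Re}\la\chi^2\psi,T\psi\ra+\hf\|\,|\nabla\chi|\psi\|^2$ for real $\chi(X)$ and operators $T$ with principal part $\hf p^2$.

\section{One electron with an infrared cut-off}\label{s:one}

For small $\si>0$ let $\vartheta(\om)\in[0,\pi/2]$ be supported in $[\si,3]$ and equal to $\pi/2$ on $[2\si,2]$, with $\vartheta^{1/2}$ a symbol of order zero. We split $v$ and $f_u$ into hard and soft parts, $v^h=v\sin\vartheta$, $v^s=v\cos\vartheta$, and likewise $f^h_u,f^s_u$. We set $\Delta_\si(u)=\int v^sf^s_u\,dk$. This function and its derivatives are $O(\si)$.

Let $H_\si$ be the one-electron Hamiltonian with form factor $v^h$ and one-photon space $\h_\si=L^2(\si/2<\om<4)$. Let $E_\si(P)$ be the infimum of its fibre. For $|u|$ up to slightly above $\beta_2$ we write $q=q(u)$ and
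\[
\G=H_\si-u\cdot P+L_\si(u),
\]
where $L_\si(u)$ is chosen so that $\inf\G=0$. Conjugating $\G\geq0$ with $e^{\pm i\varphi(x)}$ gives
\begin{equation}\label{vel}
\pm(p-u)\circ\nabla\varphi\le\G+\hf|\nabla\varphi|^2 .
\end{equation}
Removing the modes with $\om\le\rho$ does not lower the infimum of $\G$, and their coupling is bounded below by $-\hf\dG(\om_u1_{\om\le\rho})-Cg^2\rho$. Therefore
\begin{equation}\label{soft}
\dG(\om1_{\om\le\rho})\le C(\G+\rho).
\end{equation}
By (\ref{vel}), for $\om\le1$,
\begin{equation}\label{Gk}
\G_k:=e^{ik\cdot x}\G e^{-ik\cdot x}+\om_u=\G-k\cdot(p-u)+\hf k^2+\om_u\ge\tfrac13(\G+\om).
\end{equation}

\begin{lemma}\label{one}
\begin{enumerate}
\item[(a)] For $|P|\le1/3$, $E_\si(P)$ is a simple eigenvalue with a gap of at least $\si/8$.
\item[(b)] $L_\si(u)+\Delta_\si(u)=L(u)+O(\si^{3/2})$, and $E_\si(P)=E(P)+\Delta_\si(\nabla E(P))+O(\si^{3/2})$ for $|P-q|\le c$. Moreover $\G\ge c\min(|P-q|^2,1)-C\si^{3/2}$.
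\item[(c)] $\G-(p-u)\cdot(P-q)\le C\,\G^2(\G+1)(\G+\si)^{-1}+C\si^{3/2}$.
\item[(d)] For $|P-q|\le c\sqrt\si$ the normalized ground state $\psi_P$ can be chosen so that $z_\si(P,u):=\la W(-f_u^h)\Omega,\psi_P\ra\ge1/4$ and $\|\partial_P^j\psi_P\|\le C_j\si^{-|j|/2}$. Also $z_\si(u):=z_\si(q,u)\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The argument goes back to \cite{Fr73,Pi03}. For any set of photon modes, with ground state energy $E'$, the function $(2E'+2\|\om^{-1/2}v\|^2)^{1/2}$ is an infimum of $1$-Lipschitz functions of $P$. Hence $E'(P-k)\ge E'(P)-|k|/2$ for $|P|\le1/3$ and all $k$. We add the shells $\rho/4<\om\le\rho$, $\rho=4^n\si/2$, one at a time, starting above $\om=1$ where there is no coupling. Suppose the gap is at least $\rho/4$. After adding the free shell, with energy $H_s$, the operator exceeds $E'+\hf H_s$ and has gap at least $\rho/8$. The coupling to the shell is form bounded by $C|g|(H_s+\rho)$. By the min-max principle the new gap is at least $\rho/16$.

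(b) Add a free field over $\h_\si$ to the model without cut-off, and rotate the two fields by the angle $\vartheta(\om)$. Then $H-u\cdot P$ becomes $\G-L_\si+\dG(\om_u)+\phi(v^s_x)$. Completing the square gives $-L\ge-L_\si-\Delta_\si$. By IMS there is a unit vector supported in some ball $|x-x_0|\le b$ with $\la\G\ra\le Cb^{-2}$. Its product with the coherent state of amplitude $-(f_u^s)_{x_0}$, with an infrared cut-off tending to zero, gives $-L\le-L_\si-\Delta_\si+Cb^{-2}+C\si^3b^2$. Take $b=\si^{-3/4}$.

The lower bound on $E_\si(P)$ now follows from $E_\si(P)\ge u'\cdot P-L_\si(u')$ with $u'=\nabla E(P)$. Let $P'$ minimize $E_\si(P')-u'\cdot P'$. Then $P'$ is close to $P$ for small $g$, and the lower bound at $P'$ together with the convexity of $E$ gives $|P'-P|^2\le C\si^{3/2}$. Since $E_\si(P)-\hf P^2$ is concave, $E_\si(P)\le u'\cdot P-L_\si(u')+\hf|P-P'|^2$. This is the upper bound. The last claim follows for $|P-q|\le c$. For other $P$ it follows by comparison with $g=0$.

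(c) Let $|P-q|\le c$ and $P'=2P-q$. As $H_\si(P)$ is quadratic in $P$, the left side equals
\[
2H_\si(P)-H_\si(P')+\hf|P-q|^2-u\cdot q+L_\si(u).
\]
By (b) and $\nabla^2E\ge3/4$ this is at most $2(H_\si(P)-E_\si(P))+C\si^{3/2}$. By (a), $H_\si(P)-E_\si(P)\le C\G^2/(\G+\si)$. If $|P-q|>c$, then $\G\ge c'>0$ and the left side is at most $C\G^2$.

(d) By (\ref{vel}) and (b), $\pm(p-u)\le C\si^{-1/2}(H_\si(q)-E_\si(q)+\si)$ on the fibre $q$. So the ground state projection is analytic and bounded for $|P-q|\le c\sqrt\si$. Let $R_k=(H_\si(q-k)+\om-E_\si(q))^{-1}$. The pull-through formula $a(k)\psi_q=-v^hR_k\psi_q$ gives
\[
(a(k)+f^h_u(k))\psi_q=-f^h_u(k)R_k\big(k\cdot(p-u)-\hf k^2\big)\psi_q .
\]
By (\ref{vel}) and (\ref{Gk}) its norm is at most $C|f_u(k)|\om^{1/2}$. So $W(f_u^h)\psi_q$ has mean photon number $O(g^2)$, and the claims follow.
\end{proof}

The next lemma says that the photons which are not close to the electron are controlled by the excitation energy.

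\begin{lemma}\label{struct}
We have $a(k)\psi=e^{-ik\cdot x}s(k)\psi+\Xi(k)$, where $s=-v^h\G_k^{-1}$. Both $s$ and $(\G+1)^{1/2}s$ are symbols of order $-3/2$, and for $n=0,1$
\[
\int dk\,\om\|(\G+1)^{n/2}\Xi(k)\|^2\le C\log(1/\si)\,\la\psi,\G^2(\G+1)^n(\G+\si)^{-1}\psi\ra .
\]
\end{lemma}

\begin{proof}
The symbol bounds follow from (\ref{vel}) and (\ref{Gk}). The identity $(\G+\om_u)a(k)=a(k)\G-v^h_x(k)$ gives $\Xi=(\G+\om_u)^{-1}a(k)\G\psi$. Split $\psi$ into its parts with $\G\le\si$, with $\G>1$, and with $\G$ in the $O(\log(1/\si))$ dyadic intervals between.

Consider a part with $\G\le\theta$, where $\theta\le1$ is the upper end of its interval. By (\ref{soft}) a dyadic shell $\om\sim\rho\ge\theta/2$ contributes at most $C\|\G\psi\|^2/\rho$ for $n=0$. The range $\om<\theta/2$ is empty for the lowest part. For the others we bound $a(k)\psi$ and $s(k)\psi$ separately and get $C\theta\|\psi\|^2$. For $n=1$ we use in addition $\|\G\Xi(k)\|\le\|a(k)\G\psi\|$ and (\ref{soft}).

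For the part with $\G>1$ we again bound the two terms separately. Here $H_f\le C(\G+1)$, and the identity above gives $\int\om\la a(k)\psi,\G a(k)\psi\ra dk\le C\|(\G+1)\psi\|^2$.
\end{proof}

\section{The comoving energy}\label{s:G}

Let $\fa=k\circ y$ be the photon dilation generator, and for $t\ge1$ set
\[
\nu=t\om-\fa=-e^{-it\om}\fa\, e^{it\om},\qquad \fm=\max(|\fa|,1),\qquad \g=t^{-1}\max(|\nu|,1)=t^{-1}e^{-it\om}\fm\, e^{it\om}.
\]
Both $\nu$ and $t\g$ are conserved by the free photon dynamics. On a function $s_x$ the operator $\nu/t$ acts as $\om_{x/t}-\fa/t$ on $s$.

Choose $\chi\in C_0^\infty(|\xi|<1/3)$ with $0\le\chi\le1$ and $\chi=1$ near $\{|\xi|\le\beta_2\}$. Choose a smooth $\cL$ with $\cL=L$ on $\{|\xi|\le\beta_1\}$, $\cL\ge L$ near $\{|\xi|\le\beta_2\}$, and $\cL=\hf\xi^2+|g|$ near $\{|\xi|\ge\beta_2\}$. We can arrange that $\cL-\hf\xi^2$ is at least $-Cg^2$ and is $O(g)$ in $C^2$. We define
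\begin{equation}\label{G}
G=G(t)=\sum_i\Big(\hf p_i^2-p_i\circ\xi_i+\cL(\xi_i)+\chi(\xi_i)\phi(v_{x_i})\Big)+V+\dG(\g).
\end{equation}
By Lemma~\ref{mellin}, $\|\g^{-1/2}v_x\|\le C|g|$ for $|x|\le t/2$. So $G$ is self-adjoint on the domain of $\sum(p_i-\xi_i)^2+\dG(\g)$, with equivalent graph norm, and
\begin{equation}\label{crude}
G\ge V+\hf\dG(\g)-Cg^2+|g|\,1(\text{some $\xi_i$ lies near $\{|\xi|\ge\beta_2\}$}).
\end{equation}

We analyse $G$ locally in $X$. Fix $0<\eps\le1/100$ and a small constant $\mu_0$. For $t^{-1+\eps}\le\mu\le\mu_0$ put
\begin{equation}\label{scales}
\si=\mu^{9/10},\qquad \ell=\mu^{-19/20},\qquad b=\mu^{-1/2-3\eps/4}.
\end{equation}
A \emph{cell of level $\mu$} is a ball $|X-tu|\le b$ with $|u_i|\le\beta_2$ and $\sum_{i<j}|tu_i-tu_j|^{-1}\le2\mu$. It is \emph{inner} if $\cL(\xi_i)=L(\xi_i)$ on it. The following quantities are all $O(\mu^\de)$:
\[
\frac1{\si\ell},\quad\frac\ell t,\quad\mu\ell,\quad\frac\mu\si,\quad\frac1{t\mu},\quad\frac1{b\sqrt\mu},\quad\frac b{t\sqrt\mu},\quad\frac{\si^2b}\mu,\quad\frac{\si^{3/2}}\mu .
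\]
We write $\lesssim$ for inequality up to a constant and a power of $\log(1/\mu)$. \emph{Negligible} means $O(\mu^\infty)$.

Given a cell, we add one auxiliary field for each electron. The one-photon space becomes $\h\oplus\h_\si^{\oplus N}$, with components numbered $0,1,\dots,N$. Let $\chi_1$ be a smooth cut-off to the ball of radius $2$, equal to one on the unit ball. Let $\Theta_i=\vartheta^{1/2}\chi_1((y-tu_i)/\ell)\vartheta^{1/2}$, and let $e_{ij}$ be matrix units. We set
\[
\Theta=\sum_i\Theta_i(e_{i0}-e_{0i}),\qquad U=\Gamma(e^\Theta),\qquad \V\psi=U(\psi\otimes\Omega).
\]
Thus $U$ moves the hard photons near the $i$-th electron into the $i$-th field. It commutes with $X$ and $p$.

A \emph{near vector} of electron $i$ is a function $s_{x_i}$, where $s$ is a symbol of order $-3/2$. It lies either in component $0$, with support in $\si/16\le\om\le5$, or in component $i$, with support in $\si\le\om\le1$. Integration by parts shows that it is negligible at distances $|y-x_i|\ge\ell/4$. Up to negligible errors, a cut-off at scale $\ell$ around electron $i$ therefore acts on it as $1$, and one around another electron acts as $0$. In particular $e^\Theta$ acts on it as the rotation by $\vartheta(\om)$.

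Let $\zeta_0(t\om)$ be a smooth cut-off to $\om\ge1/t$, equal to one for $\om\ge2/t$. Let $d=\sum_id_i$ with $d_i=\zeta_0(t\om)(f^s_{u_i})_{tu_i}$ in component $0$. Since $\si b\ll1$, the part of $d_i$ above frequency $\si/16$, cut off smoothly, is a near vector. We denote by $\dG^\circ$ and $\phi^\circ$ the operators formed with $a^\circ=a+d$ instead of $a$. The comparison operator is
\[
G_1=\sum_i\G_i+\dG^\circ_0(\g),
\]
where $\G_i$ is the operator $\G$ of electron $i$ and field $i$ at velocity $u_i$. The summands are non-negative and commute. We use the norms
\[
|\psi|_1^2=\la G_1+\mu\ra_\psi,\qquad |\psi|_2^2=\la(G_1+\mu)(G_1+1)\ra_\psi,\qquad|\psi|_*^2=\Big\la\frac{G_1^2(G_1+1)}{G_1+\si}\Big\ra_\psi .
\]
Note that $|\psi|_*\le|\psi|_2\le C(|\psi|_1+|\psi|_*)$. By IMS, cut-offs in $X$ at scale $b$ are bounded for $|\cdot|_1$. An operator $\mathcal R$ is \emph{small} if for all $\psi$ supported in the cell and all $\psi'$
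\[
|\la\psi',\mathcal R\psi\ra|\le C\mu^\de|\psi'|_1|\psi|_1,\qquad\|\mathcal R\psi\|\le C\mu^\de|\psi|_2 .
\]
A self-adjoint one-photon operator $e=e(X)$ is of \emph{type $(\lambda,\lambda')$} if the following hold.
\begin{itemize}
\item It acts within $\si/16\le\om\le5$, and $\|\om^{-1/2}e\,\om^{-1/2}\|\lesssim\lambda$.
\item Component $0$ of its range lies in $|y|\le2t/5$, up to $O((t\si)^{-\infty})$.
\item It maps near vectors in the auxiliary components to vectors of norm $\lesssim\lambda'$.
\end{itemize}

\begin{lemma}\label{terms}
Let $\psi$ be supported in the cell.
\begin{enumerate}
\item[(a)] Functions of $X$ of size $O(\mu^{1+\de})$ are small. So is $\phi^\circ(h(X))$, provided that $\|h_0\|+\|\g^{-1/2}h_0\|\le C\mu^{1/2+\de}$ and $\|h_i\|\le C\mu^{1+\de}$ for $i\ge1$.
\item[(b)] If $e$ is of type $(\mu^\de,\mu^{1+\de})$, then $\dG^\circ(e)$ is small. If $e$ is of type $(1,\mu^\infty)$, then the expectations of $\dG^\circ(e)$ and $(p_i-u_i)\circ\dG^\circ(e)$ in $\psi$ are $\lesssim|\psi|_*^2+\mu^\de|\psi|_1^2$ in modulus.
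\item[(c)] Let $\mathcal E=\si\phi^\circ(h(X))+\si c(X)$, where $h$ is a near vector in component $0$ supported in $\om\le2\si$ and $c$ is bounded. Suppose that $X$-derivatives of $h$ and $c$ gain a factor $\si$. Then $|\la(p_i-u_i)\circ\mathcal E\ra_\psi|\le C\mu^\de|\psi|_1^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This follows from the usual bounds on field operators. By (\ref{soft}) the photon number of field $i$ is $\lesssim\G_i/\si+1$.

(b) Let $\w=\g^2/(\g+\si)$ on component $0$ and $\w=\om$ on the others. The function $r^2/(r+\si)$ is superadditive. With Lemma~\ref{struct} this gives $a^\circ\psi=\Xi^{\rm near}+\Xi$, where $\Xi^{\rm near}$ is a vector valued near vector in the auxiliary components and
\[
\|\w^{1/2}\Xi\|\lesssim\min(|\psi|_1,|\psi|_*),\qquad\|(G_1+1)^{1/2}\w^{1/2}\Xi\|\lesssim|\psi|_* .
\]
By Lemma~\ref{mellin}(c), summed over dyadic shells,
\[
\|\w^{-1/2}e\,\w^{-1/2}\|\lesssim\lambda,\qquad\|\w^{-1/2}e\,\Xi^{\rm near}\|\lesssim\lambda'\si^{-1/2}\|\psi\|,
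\]
up to negligible terms. We insert this into $\la a^\circ\psi',e\,a^\circ\psi\ra$ and $\la(p_i-u_i)a^\circ\psi,e\,a^\circ\psi\ra$, and use $p_i^2\le C(G_1+1)$. This proves the form bounds. For the norm bound, write $\dG^\circ(e)\psi=a^{\circ*}\Xi'$ with $\Xi'=e\,a^\circ\psi$, and use
\[
\|a^{\circ*}\Xi'\|\le\|\dG^\circ(\w)^{1/2}\w^{-1/2}\Xi'\|+\|\Xi'\|,\qquad \dG^\circ(\w)\le C(G_1+1).
\]

(c) At $X=tu$ the operator $\mathcal E$ commutes with $\G_i$ and $p_i$, and $\mathcal E^2\le C\si(G_1+\si)$ by Lemma~\ref{mellin}(a). By (\ref{vel}), $\pm(p_i-u_i)\mathcal E\le\theta\G_i+\mathcal E^2/\theta$, and we take $\theta=\mu^{2/5}$. The variation of $\mathcal E$ over the cell contributes at most $C\mu^{-1/2}|\psi|_1\cdot\si b\,(\si^{1/2}|\psi|_1+\si\|\psi\|)\le C\si^2b\mu^{-1}|\psi|_1^2$.
\end{proof}

\begin{proposition}\label{dec}
Replace $\cL$ by $L$ in (\ref{G}). On vectors supported in the cell,
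\[
U\Big(G+\sum_i\dG_i(\om_{\xi_i})\Big)U^*=G_1+V_u+\mathcal R,
\]
where $\mathcal R$ is small and $V_u$ is a number between $\hf V(tu)$ and $2V(tu)$.
\end{proposition}

\begin{proof}
The one-photon operator $\g'=\g\oplus\bigoplus_i\om_{\xi_i}$ changes by $e=\int_0^1e^{r\Theta}[\Theta,\g']e^{-r\Theta}dr$. By Lemma~\ref{mellin} we may replace $\g$ by $\nu/t$ next to $\Theta_i$. The entries of $[\Theta,\g']$ are then, up to signs and adjoints,
\[
[\Theta_i,\om_{\xi_i}]+t^{-1}(\fa-k\cdot x_i)\Theta_i .
\]
So $e$ is of type $((\si\ell)^{-1}+\ell/t,\,1/t)$, and also $\|ed\|\lesssim1/t$. By Lemma~\ref{terms}, $\dG(e)$ is small. The coupling $\phi(v_{x_i})$ becomes $\phi_i(v^h_{x_i})+\phi_0(v^s_{x_i})$, up to a negligible term.

Let $P_i=p_i+\dG_i(k)$ and $q_i=q(u_i)$. The terms of electron $i$ and field $i$ add up to
\[
\G_i+L(u_i)-L_\si(u_i)-(\xi_i-u_i)\circ(P_i-q_i)+O(b^2/t^2).
\]
The term linear in $\xi_i-u_i$ is small. Indeed, Lemma~\ref{one}(b) gives $\pm(P_i-q_i)\le C\mu^{-1/2}(\G_i+\mu)$ and $\|(P_i-q_i)\psi\|\le C|\psi|_2$, while $|\xi_i-u_i|\le b/t$.

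With $h=\sum_iv^s_{x_i}$, the terms of field $0$ are
\[
\dG_0(\g)+\phi_0(h)=\dG_0^\circ(\g)+\phi^\circ(h-\g d)+\la d,\g d\ra-2\,\mathrm{Re}\la d,h\ra .
\]
Now $\fa$ annihilates functions homogeneous of degree $-3/2$. With Lemma~\ref{mellin}(b) this gives $\|\g d-\sum_iv^s_{tu_i}\|\le C/t$. Moreover $\g\geq1/t$ and $\|\g^{-1/2}(v^s_{x_i}-v^s_{tu_i})\|\le Cb\si^{3/2}$. Hence the linear term is small. The constant term equals
\[
-\sum_i\Delta_\si(u_i)-\sum_{i\ne j}\mathrm{Re}\la d_j,v^s_{tu_i}\ra+O(\si^2b+t^{-1}\log t).
\]
The first sum cancels $\sum_i(L-L_\si)(u_i)$ up to $O(\si^{3/2})$. Each term of the second sum is the Fourier transform of a symbol of order $-2$, so it is at most $Cg^2/|tu_i-tu_j|$. We add these terms to $V(tu)$ to obtain $V_u$. Finally $V(X)-V(tu)=O(b\mu^2)$.
\end{proof}

To pass to global statements, let $t^{-1+\eps}\le\ka\ll\mu_0$ and
\[
\mu(X)=\ka+\sum_{i<j}|x_i-x_j|^{-1}.
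\]
Then $|\nabla\mu|\le C\mu^2$. We cover $\{\mu(X)\le\mu_0/2\}$, with bounded overlap, by balls of radius $b(\mu_m)$, where $\mu_m$ is the value of $\mu(X)$ at the centre. We add the \emph{core} $\{\mu(X)>\mu_0/4\}$, for which we put $\mu_m=\mu_0$. Choose $\chi_m,\tilde\chi_m$ supported in these sets and varying at scale $b(\mu_m)$, with $\sum\chi_m^2=1$ and $\tilde\chi_m\chi_m=\chi_m$.

We apply Proposition~\ref{dec} on the cells, and (\ref{crude}) on the core and on the remaining balls. For $\mu_0$ small and $g^2\ll\alpha\mu_0$, IMS gives
\begin{equation}\label{lower}
G\ge-C\ka^{1+\de},\qquad G+\ka\ge c\min(\mu(X),\mu_0).
\end{equation}

\section{Decay of the comoving energy}\label{s:prop}

Let $H(t)$ be $H$ with $\phi(v_{x_i})$ replaced by $\chi(\xi_i)\phi(v_{x_i})$, and let $\D=\partial_t+i[H(t),\,\cdot\,]$. With $A=\sum_ip_i\circ x_i+\dG(\fa)$ we have
\[
tG=tH(t)-A+t\sum_i\cL(\xi_i)+\dG(t\g-\nu).
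\]
The terms $V$ and $H_f$ are homogeneous of degree $-1$ under dilations, and $(k\cdot\nabla_k+\frac32)v=v+w$ with $w=g\om\varrho'(\om)/\sqrt{2\om}$. Hence
\begin{equation}\label{DG}
\D(tG)=\sum_i\Big(-\hf p_i^2+\cL(\xi_i)+(p_i-\xi_i)\circ\nabla\cL(\xi_i)-\chi(\xi_i)\phi\big(w_{x_i}+i(t\g-\nu)v_{x_i}\big)\Big).
\end{equation}
All interactions between the electrons have dropped out. What is left measures how the dressing of each electron breaks scale invariance. We compensate for it by translating the dressing instead of dilating it.

Let $\ka=\ka(t)\ge t^{-1+\eps}$ with $|\dot\ka|\le\ka/t$. In the following definition $\si$ and $\ell$ are given by (\ref{scales}) with $\mu=\mu(X)$. Let $\zeta(\om)$ be a symbol of order zero, supported in $[\si/8,5]$ and equal to one on $[\si/4,4]$, and let $\varsigma=\om\zeta\zeta'$. We set
\begin{gather*}
\fb_i=\zeta\,\Big(k\circ\big((y-x_i)\chi_1((y-x_i)/\ell)\big)\Big)\,\zeta,\qquad B_i=\dG(\fb_i)+\phi\big((i\varsigma f_{\xi_i})_{x_i}\big),\\
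B=\chi_1\big(\mu(X)/2\mu_0\big)\prod_j\chi(\xi_j)\sum_iB_i,\qquad G^\sharp=G+B/t .
\end{gather*}

After conjugation with $U$, the operator $\fb_i/t$ is of type $(\ell/t,1/t)$, and it maps $d$ to a vector of norm $\lesssim1/t$. So $B/t$ is small in each cell of the covering. Everywhere it is bounded relative to $G+1$, with bound $O(t^{-\de})$. Hence Proposition~\ref{dec} holds for $G^\sharp$. For large $t$, so does (\ref{lower}), and the forms $G+\ka$ and $G^\sharp+\ka$ are equivalent.

\begin{proposition}\label{vir}
For $\psi$ supported in an inner cell of the covering,
\[
\la\psi,\D(tG^\sharp)\psi\ra\lesssim|\V\psi|_*^2+\mu^\de|\V\psi|_1^2 .
\]
\end{proposition}

\begin{proof}
We treat each $i$ separately and drop the index. A term is \emph{admissible} if its expectation obeys the stated bound.

In (\ref{DG}) the term with $t\g-\nu$ is admissible by Lemma~\ref{mellin}(b). The remaining terms equal $-\hf p^2+p\circ q(\xi)-E(q(\xi))-\phi(w_x)$. Replacing $\xi$ by $u$ produces $(p-u)\circ(q(\xi)-q)+O(b^2/t^2)$. This is admissible by (\ref{vel}), since $q(x/t)$ is a gradient.

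Next consider the part of $\D B_i$ in which $\mu(X)$ is differentiated. We have
\[
\D\log\mu=O(1/t)+(p-\xi)\circ\nabla\log\mu,\qquad|\nabla\log\mu|\le C\mu .
\]
The operator $\mu\partial_\mu\fb$ annihilates near vectors with frequencies in $[\si,1]$, up to negligible errors. After conjugation it is therefore of type $(\ell,\mu^\infty)$. Its action on $d$, and the derivative of $i\varsigma f_\xi$, give near vectors in component $0$ with $\om\le2\si$. Since $\mu\ell\le1$ and $\mu\le\si$, these terms are admissible by Lemma~\ref{terms}. The same holds for the term with $\D\xi=(p-\xi)/t$, and for the replacement of $f_\xi$ by $f_u$.

We compute the rest of $\D B_i$. Put $e^0=i[\om,\fb]$ and $\mathbf e=-\nabla_x\fb$, at fixed $\mu$. These operators have $\lambda=1$, and they act on the near vectors of our electron as $\zeta^2\om$ and $\zeta^2k$. Commutators with the couplings of the other electrons are negligible. Also $-i\fb v_x=(\zeta^2v+w+\varsigma v)_x$ up to a negligible error. We obtain
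\[
\dG(e^0)-p\circ\dG(\mathbf e)+\phi\big((\zeta^2v+w+\varsigma v-\varsigma\om f_u)_x\big)+p\circ\phi\big((\varsigma kf_u)_x\big)-2\int\varsigma vf_u\,dk .
\]
Here $\om_uf_u=v$. The function $\om^2vf_u$ does not depend on $\om$ near zero, so $2\int\varsigma vf_u=\int(1-\zeta^2)vf_u$. Adding the terms from (\ref{DG}), we see that $\phi(w_x)$ cancels. The result is
\begin{multline*}
\hf p^2-u\cdot p+L(u)+\dG(e^0-u\cdot\mathbf e)+\phi(\zeta^2v_x)-\int(1-\zeta^2)vf_u\,dk\\
-(p-u)\circ\Big(p-q+\dG(\mathbf e)-\phi\big((\varsigma kf_u)_x\big)\Big).
\end{multline*}

On $\psi\otimes\Omega$ we may add $\dG_i(\om_u)$ to $\dG(e^0-u\cdot\mathbf e)$, and $\dG_i(k)$ to $\dG(\mathbf e)$. The extended one-photon operators then commute with $e^\Theta$ on near vectors, up to negligible errors. So conjugation with $U$ changes them by operators of type $(1,\mu^\infty)$ which annihilate $d$ up to negligible errors. These changes are admissible.

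On field $0$ we pass to $a^\circ$. Since $(e^0-u\cdot\mathbf e)d=\zeta^2v^s_{tu}$ up to a negligible error,
\[
\dG_0(e^0-u\cdot\mathbf e)+\phi_0(\zeta^2v^s_x)=\dG_0^\circ(e^0-u\cdot\mathbf e)-\int\zeta^2v^sf_u^s\,dk+\text{small}.
\]
The first term on the right is admissible. The two integrals over $k$ add up to $-\Delta_\si(u)$, because $v^s=v$ where $\zeta\neq1$. Likewise, $\dG_0(\mathbf e)-\phi_0((\varsigma kf_u)_x)$ is $\dG_0^\circ(\mathbf e)$ plus an operator $\mathcal E$ as in Lemma~\ref{terms}(c), up to negligible terms. Modulo admissible terms we are left with
\[
\G_i-(p_i-u_i)\cdot(P_i-q_i)+L(u_i)-L_\si(u_i)-\Delta_\si(u_i).
\]
This is bounded above as claimed, by Lemma~\ref{one}(b),(c).
\end{proof}

Let $\mathcal D$ be the space spanned by the vectors $\varphi(H)\Psi$, where $\varphi\in C_0^\infty((-\infty,\Sigma))$ and $\Psi$ has compact support in $X$. It is dense in $1(H<\Sigma)\hil$. For $\Phi\in\mathcal D$ and $\Phi_t=e^{-itH}\Phi$, Lemma~\ref{maxvel} gives
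\begin{equation}\label{cone}
\|1(|X|\ge\beta_0t)\Phi_t\|+\|(H-H(t))\Phi_t\|=O(t^{-\infty}).
\end{equation}
The following is our main estimate.

\begin{proposition}\label{decay}
Let $\eps=10^{-5}$, let $g$ be small, and let $\Phi\in\mathcal D$ be a unit vector. For all large $t$ there is $\psi$ with
\[
\|\psi-\Phi_t\|\le1/4,\qquad\la\psi,G(t)\psi\ra\le Ct^{-1+\eps},
\]
supported where $|\xi_i|\le\hf(\beta_0+\beta)$ and $|x_i-x_j|\ge t^{1-2\eps}$ for all $i\ne j$.
\end{proposition}

\begin{proof}
For $K=tG$ or $K=tG^\sharp$, and for $M=M(t)$, let $R=M(K+M)^{-1}$. By (\ref{cone}),
\begin{equation}\label{dR}
\frac d{dt}\la\Phi_t,R\Phi_t\ra=-\frac1M\la R\Phi_t,\D K\,R\Phi_t\ra+\dot M\la\Phi_t,K(K+M)^{-2}\Phi_t\ra+O(t^{-\infty}).
\end{equation}
To justify this, conjugate with the dilation by $t$ and with $e^{iX^2/2t}$. Then $K$ becomes a $C^1$ family with a fixed domain. The generator of the dynamics $H(t)$ becomes $K$-bounded, because $|\nu|\le t\g$. Only the commutator form on $D(K)$ enters (\ref{dR}).

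\emph{Step 1.} Let $\ka_1$ be a small constant, $|g|\ll\ka_1$, and let $T$ be large. Take $K=tG$ and the constant $M=\ka_1T+T^\eps$. By (\ref{DG}), (\ref{crude}) and Lemma~\ref{mellin},
\[
\la\psi,\D K\psi\ra\le C|g|\,\|\psi\|\,\la\psi,(G+1)\psi\ra^{1/2}.
\]
For $t\le T$ the first term in (\ref{dR}) is therefore at least $-C|g|M^{-1}(1+\sqrt{M/t})$. We start at a fixed large time. There $\la R\ra\to1$ as $T\to\infty$. Integrating up to $T$, we get $\la\Phi_T,R\Phi_T\ra\ge1-C|g|/\ka_1$ for large $T$.

For $t\ge T$ we take $K=tG^\sharp$, $\ka(t)=\ka_1T/t+t^{-1+\eps}$ and $M=t\ka$. At $t=T$ this changes $R$ by $o(1)$.

\emph{Step 2.} Let $t\ge T$ and $\psi=R\Phi_t$, so that $(G^\sharp+\ka)\psi=\ka\Phi_t$. Put $Q_m=\la\tilde\chi_m\psi,(G^\sharp+\ka)\tilde\chi_m\psi\ra$. By (\ref{lower}), $Q_m\ge c\mu_m\|\tilde\chi_m\psi\|^2$. By IMS,
\[
\sum_m\mu_m^\de Q_m\le\ka\sum_m\mu_m^\de\|\tilde\chi_m\psi\|\,\|\tilde\chi_m\Phi_t\|+C\mu_0^{\eps}\sum_m\mu_m^{1+\de}\|\tilde\chi_m\psi\|^2 .
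\]
We absorb the last term and apply the Cauchy--Schwarz inequality. Since $\mu_m\ge\ka$,
\begin{equation}\label{weighted}
\sum_m\mu_m^\de Q_m\le C\ka^{1+\de}.
\end{equation}

In an inner cell let $\psi_m=\V\chi_m\psi$. Proposition~\ref{dec} gives $|\V\tilde\chi_m\psi|_1^2\le CQ_m$ and
\[
(G_1+V_u+\ka)\psi_m=\ka\V\chi_m\Phi_t+r_m,\qquad r_m=-\mathcal R\psi_m-i\,\nabla\chi_m\circ(p-\xi)\,\V\tilde\chi_m\psi .
\]
By the smallness of $\mathcal R$, by (\ref{vel}), and since $(b\sqrt\mu)^{-1}\le\mu^\de$,
\[
\|(G_1+\mu_m)^{-1/2}r_m\|+\|r_m\|\le C\mu_m^\de\big(|\psi_m|_2+Q_m^{1/2}\big).
\]
We apply $((G_1+1)/(G_1+\si))^{1/2}$ to the equation, and use $|\psi_m|_2\le C(|\psi_m|_1+|\psi_m|_*)$ to absorb one term. This gives
\[
|\psi_m|_*^2\le C\ka^2\si^{-1}\|\chi_m\Phi_t\|^2+C\mu_m^{2\de}Q_m .
\]
Now $\si\ge\ka^{9/10}$. By Proposition~\ref{vir} and (\ref{weighted}), the sum of $\la\chi_m\psi,\D K\chi_m\psi\ra$ over the inner cells is at most $C\ka^{1+\de}$.

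On the core, $\mu(X)$ is bounded below, so $\la\chi_m\psi,\D K\chi_m\psi\ra\le C\|(G^\sharp+1)\chi_m\psi\|^2$. By the equation for $\psi$ and (\ref{weighted}), this is at most $C(\ka^2+Q_m)\le C\ka^{1+\de}$.

On the other balls some $|\xi_i|$ exceeds $\beta$. By (\ref{cone}) and IMS with nested cut-offs at scale $t$, each of which gains $(t^2\ka)^{-1}\le1/t$, the vector $\psi$ is $O(t^{-\infty})$ for $|X|\ge\hf(\beta_0+\beta)t$. By the equation for $\psi$ the same holds in the graph norm. So these balls contribute $O(t^{-\infty})$.

The localization error for $\D K$ is $\hf\sum_m\|\,|\nabla\chi_m|\psi\|^2\le C\ka^{1+\de}$, again by (\ref{weighted}). Altogether $\la\psi,\D K\psi\ra\le C\ka^{1+\de}+O(t^{-\infty})$.

\emph{Step 3.} We have $0\le\dot M\le M/t$, so by (\ref{lower}) the second term in (\ref{dR}) is at least $-C\ka^\de/t$. Thus
\[
\frac d{dt}\la\Phi_t,R\Phi_t\ra\ge-C\ka^\de/t-O(t^{-\infty}).
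\]
For large $T$ and all $t\ge T$ it follows that $\la\Phi_t,R\Phi_t\ra\ge1-C|g|/\ka_1-C\ka_1^\de$. We choose first $\ka_1$ and then $g$ small. Since $0\le R\le1+C\ka^\de$, we get $\|R\Phi_t-\Phi_t\|\le1/5$.

For large $t$ we have $\ka\le2t^{-1+\eps}$ and $\la G+\ka\ra_{R\Phi_t}\le C\ka$. Finally we multiply $R\Phi_t$ by a smooth cut-off to the stated region. By (\ref{lower}) and Step 2 this changes the vector by $o(1)$, and by IMS it preserves the energy bound.
\end{proof}

\section{Scattering states and their completeness}\label{s:scat}
 
We first describe the states of low comoving energy. Consider an inner cell of level $\mu\le t^{-0.98}$. For $\F$-valued functions $F(P)$ supported in $|P-q(u)|\le c\sqrt\si$ we define the isometry
\[
\J_tF=\int^\oplus dP\;\bigotimes_i\psi_{P_i}\otimes W(D_t)e^{-itH_f}F(P),\qquad D_t=\sum_i\big(f_{u_i}e^{-it\om}-(f^s_{u_i})_{tu_i}\big).
\]
Here $\psi_{P_i}$ belongs to electron $i$ and field $i$, and the last factor belongs to field $0$. To compare different cells we use the contraction
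\[
\Lambda_t=\Gamma\big(1(\fm\le t^{1/20})\big)\,e^{itH_f}W_t(X)^* .
\]
It does not depend on the cell, and it commutes with $X$. We write $[\psi]^2=\mu^{-1}\la\psi,(G+\mu)\psi\ra$ and $Z=\prod_iz_\si(u_i)$.

\begin{lemma}\label{low}
\begin{enumerate}
\item[(a)] Let $\psi$ be supported in the cell, and let $1\le\rho\le t^{1/100}$. There is $F$ in the spectral subspace $|P-q(u)|\le\rho\sqrt\mu$, $\dG(\fm)\le\rho^2t\mu$ such that
\begin{equation}\label{approx}
\|\V\psi-\J_tF\|+\|\Lambda_t\psi-ZF\|\lesssim\rho^{-1}[\psi].
\end{equation}
\item[(b)] Let $F$ be in this subspace with $\rho=1$. Let $\tilde\chi$ be a cut-off to the cell, and suppose that $(1-\tilde\chi)\J_tF$ is negligible. Then $\psi=\tilde\chi\V^*\J_tF$ satisfies $[\psi]\le C\|F\|$, and the left side of (\ref{approx}) is at most $Ct^{-\de}\|F\|+O(t^{-\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
e^{it\om}(D_t+d)=\sum_if_{u_i}\big(\zeta_0+(1-\zeta_0)(1-e^{it\om_{u_i}})\big).
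\]
This function and its image under $\fa$ have squared norm $O(\log t)$. So $|\cdot|_1$ is replaced by an equivalent norm if we use $-D_t$ instead of $d$ in the definition of $G_1$.

(a) By Proposition~\ref{dec}, $|\V\psi|_1^2\le C\mu[\psi]^2$. We project $\V\psi$ onto the ground states $\psi_{P_i}$ and onto the stated ranges of $P$ and of the displaced photon energy. By Lemma~\ref{one}(a),(b) and Chebyshev's inequality the error is $O(\rho^{-1}[\psi])$. This defines $F$.

We now express $\Lambda_t\psi$ through $\V\psi$. By Lemma~\ref{mellin}, $e^\Theta-1$ is negligible on the modes with $t\g\le t^{1/20}$. Next, $e^\Theta$ maps the argument of $W_t(X)$ to $D_t\oplus\bigoplus_i(-f^h_{u_i})_{x_i}$, with an error $\lesssim\si b+b/t$. The mean photon number of $\V\psi$ is $\lesssim t\mu[\psi]^2$. Up to $O(t^{-1/4}[\psi])$, the vector $\Lambda_t\psi$ is therefore obtained from $\V\psi$ by the following contraction: apply $\Gamma(1(\fm\le t^{1/20}))e^{itH_f}W(D_t)^*$ to field $0$, and pair field $i$ with $W(-(f_{u_i}^h)_{x_i})\Omega$. This contraction maps $\J_tF$ to $\prod_iz_\si(P_i,u_i)F$. By Lemma~\ref{one}(d) the product is $Z+O(\rho\sqrt{\mu/\si})=Z+O(1/\rho)$.

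(b) Lemma~\ref{one}(b) gives $|\tilde\chi\J_tF|_1^2\le C\mu\|F\|^2$. By Proposition~\ref{dec}, the expectation of $G+\mu+\sum_i\dG_i(\om_{\xi_i})$ in $U^*\tilde\chi\J_tF$ is at most $C\mu\|F\|^2$. The component of this vector along the auxiliary vacuum is $\psi$, so $[\psi]\le C\|F\|$. The rest has squared norm at most $C\mu\si^{-1}\|F\|^2$. We conclude as in (a).
\end{proof}

Take $N=1$, $\eps=1/100$ and $\mu=t^{-0.99}$. Part (b), applied to a wave packet of width $t^{1/2}$ centred at $tu$, gives a unit vector with $[\psi]\le C$. We apply (a) to it at the levels $\mu$ and $\mu'\in[\mu,2\mu]$. Both $z_\si(u)$ and $z_{\si'}(u)$ then equal $\|\Lambda_t\psi\|+O(t^{-\de})$. Hence $z_\si$ converges, at a rate $O(\si^\de)$, to a function $z$. Since $z_\si$ has Lipschitz constant $O(\si^{-1/2})$, the limit is H\"older continuous.

For general $N$ we set $\Lambda_t'=\prod_iz(\xi_i)^{-1}\Lambda_t$. We call $\psi$ \emph{relaxed at time $t$} if it is supported where $|\xi_i|\le\hf(\beta+\beta_1)$ and $|x_i-x_j|\ge t^{0.995}$, and if $[\psi]\le C$ for $\mu=t^{-0.99}$. We apply (a) to a quadratic partition of such a vector into cells of this level and sum the squares. This gives
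\begin{equation}\label{iso}
\|\Lambda_t'\psi\|=\|\psi\|+O(t^{-\de})\qquad\text{for relaxed }\psi .
\end{equation}
Differences of relaxed vectors are relaxed. So a relaxed vector is determined by $\Lambda'_t\psi$ up to $O(t^{-\de})$.

Let $\eta=10^{-4}$. We call $F\in\hil_\as$ \emph{tame at time $T$} if the following hold.
\begin{itemize}
\item $\|F\|\le C$, and $F$ is supported where $|u_i-u_j|\ge T^{-\eta}$ for $i\ne j$.
\item $F$ lies in the spectral subspace $\dG(\fm)\le T^\eta$.
\item $\|\partial_p^jF\|\le C_jT^{C+(1/2+\eta)|j|}$ for all $j$, where $F$ is extended by zero.
\end{itemize}
A tame vector is tame at all later times.

\begin{proposition}\label{cook}
Let $F$ be tame at time $T$. There are relaxed vectors $\Psi_t$, $T\le t\le2T$, such that
\[
\|\Lambda_t'\Psi_t-e^{-iS_t}F\|+\|e^{itH}\Psi_t-e^{iTH}\Psi_T\|\le CT^{-\de}.
\]
The constants depend only on those in the definition of tameness.
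\end{proposition}

\begin{proof}
Write $F=\sum_mF_m$, using a smooth partition of unity in $p$ into cubes of side $T^{-1/2+2\eta}$. To a cube with centre $q(u)$ we attach the moving cell with centre $tu$, with $\eps=1/100$ and $\mu=T^{-0.99}$. We set
\begin{equation}\label{Psi}
\Psi_t=\sum_m\V_{m,t}^*\,\J_{m,t}\,e^{-iS_t}F_m .
\end{equation}
By non-stationary phase in $P$ and Lemma~\ref{one}(d), the $m$-th term is negligible outside $|X-tu|\le CT^{1/2+2\eta}$. This radius is much smaller than $b$. These balls have bounded overlap, so all errors below add in squares. After a negligible modification by cut-offs, Lemma~\ref{low}(b) shows that $\Psi_t$ is relaxed and gives the first bound.

For the second bound we use Cook's method on one term. Up to negligible linear terms,
\[
U\Big(H+\sum_i\dG_i(\om)\Big)U^*+i\dot UU^*=\sum_iH_{\si,i}+\dG_0(\om)+\sum_i\phi_0(v^s_{x_i})+V(X)+\dG(e),
\]
where $e=e^\Theta\om e^{-\Theta}-\om+i(\partial_te^\Theta)e^{-\Theta}$. The operator $e$ is negligible on near vectors. It is also negligible on $f_{u_i}e^{-it\om}$, by non-stationary phase, and on the modes with $t\g\le T^\eta$, by Lemma~\ref{mellin}. Put $\varphi=\J_te^{-iS_t}F_m$. By the pull-through formula, $a(\cdot)\varphi$ is a sum of vectors of these three kinds, and its photon number is polynomially bounded in $T$. Hence $\dG(e)\varphi$ is negligible.

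Replacing $X$ by $tu$ in $v^s_{x_i}$ and in $V$ costs $O(\si^2bT^\eta+bT^{-2+2\eta})=O(T^{-1.2})$ relative to $\|F_m\|$. With $h_t=\sum_iv^s_{tu_i}$ we have $i\dot D_t=\om D_t+h_t$. So the remaining Hamiltonian preserves the range of $\J_t$ under its evolution, and acts on the argument of $\J_t$ as multiplication by
\[
\sum_iE_\si(P_i)+V(tu)+\mathrm{Re}\la D_t,h_t\ra .
\]
Here
\[
\mathrm{Re}\la D_t,h_t\ra=-\sum_i\Delta_\si(u_i)+\sum_{i,j}\int f_{u_j}v^s\cos(t\om_{u_i})\,dk-\sum_{i\ne j}\int f^s_{u_j}v^s\cos\big(tk\cdot(u_i-u_j)\big)dk .
\]
The second sum is negligible, because its radial integral is the Fourier transform of a smooth even function. In the third we may drop the cut-offs at negligible cost. After symmetrizing in $k$ we use
\[
\frac{g^2}2\int\frac{\cos(k\cdot r)\,dk}{\om^2-(k\cdot u_j)^2}=\frac{\pi^2g^2}{\sqrt{r^2-|u_j\times r|^2}} .
\]
By Lemma~\ref{one}(b), the multiplier is $\sum_iE(P_i)+\gamma(u)/t+O(T^{-1.3})=\partial_tS_t+O(T^{-1.3})$. Integration over $[T,2T]$ finishes the proof.
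\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F$ be tame at time $T$. We apply Proposition~\ref{cook} on the intervals $[2^nT,2^{n+1}T]$. By (\ref{iso}), the two vectors obtained at a common endpoint $t$ differ by $O(t^{-\de})$. Hence $\Out F=\lim e^{itH}\Psi_t$ exists, and
\begin{equation}\label{rate}
\|e^{-itH}\Out F-\Psi_t\|\le Ct^{-\de},\qquad t\ge T .
\end{equation}
By (\ref{iso}) the limit is independent of all choices, linear in $F$, and of norm $\|F\|$. The vectors which are tame at some time are dense, so $\Out$ extends to an isometry.

(a), (b) Let $F$ be smooth in $p$, with compact support away from the planes $p_i=p_j$. The almost disjoint supports in (\ref{Psi}) give $\limsup\|\Psi_t\|\le C\|F\|$, whatever the photon content of $F$. So $e^{-itH}\Out F-\Psi_t\to0$ for all such $F$, and we can read off the assertions from (\ref{Psi}).

On the $m$-th term $X/t=u+o(1)$. This gives the first limit in (b). Next, $(e^\Theta-1)e^{-it\om}h$ is negligible, and $\la e^{-it\om}h,D_t\ra=\la h,f\ra$ for large $t$. The Weyl relations give the second limit.

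For fixed $\tau$ we have $\|e^{\Theta(t+\tau)}-e^{\Theta(t)}\|\le C/\ell$, $S_{t+\tau}-S_t\to\tau\sum_iE(p_i)$, and
\[
D_{t+\tau}=D_t+e^{-it\om}(e^{-i\tau\om}-1)f+O(\si).
\]
So, up to $o(1)$, shifting $t$ by $\tau$ in (\ref{Psi}) amounts to applying to $F$ the operator
\[
e^{-i\tau\sum_iE(p_i)}\,e^{i\,\mathrm{Im}\la f,(e^{-i\tau\om}-1)f\ra}\,W\big((e^{-i\tau\om}-1)f\big)\,e^{-i\tau H_f}=e^{-i\tau H_\as}.
\]
This proves (a).

(c) We have $\Lambda_te^{-itH}\Out F-\prod_iz(\xi_i)e^{-iS_t}F\to0$. Moreover $\Gamma(1(\fm\le t^{1/20}))\to1$ strongly, and $e^{iS_t}\varphi(X/t)e^{-iS_t}\to\varphi(u)$ strongly. This gives (c).

(d) Let $\Phi\in\mathcal D$ be a unit vector, and let $\psi$ be given by Proposition~\ref{decay} at a large time $t$. It is relaxed. We claim that $e^{iS_t}\Lambda'_t\psi$ is within $o(1)$ of a vector which is tame at time $t$.

Let $\chi_m$ be a quadratic partition of unity into cells with $\eps=10^{-5}$ and level $\mu=N^2t^{-1+2\eps}$. We apply Lemma~\ref{low}(a) to $\chi_m\psi$ with $\rho=t^\eps$. Since $\sum_m[\chi_m\psi]^2\le C$, we get
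\[
\Lambda'_t\psi=\sum_m\chi_m(X)F_m+o(1).
\]
As $\rho\sqrt\mu\,b\ge t^\eps$, we can multiply each term by a smooth cut-off to $|p-q(u)|\le2\rho\sqrt\mu$ at negligible cost. Let $F$ be $e^{iS_t}$ times the resulting sum. On its support $|u_i|<\beta$ and $|u_i-u_j|\ge\hf t^{-2\eps}$, and $\dG(\fm)\le Ct^{4\eps}$ on it. Each $p$-derivative costs at most $C(b+t\rho\sqrt\mu)\le t^{1/2+\eta}$. So $F$ is tame at time $t$, with constants independent of $t$.

Let $\Psi_t$ be the vector of Proposition~\ref{cook} for this $F$ and $T=t$. Then $\Lambda'_t(\psi-\Psi_t)=o(1)$, so $\psi-\Psi_t=o(1)$ by (\ref{iso}). With (\ref{rate}) we obtain $\|\Phi-\Out F\|\le1/4+o(1)$.

By density, every unit vector in $1(H<\Sigma)\hil$ is within distance $1/4$ of the range of $\Out$. By (a), the projection onto the orthogonal complement of this range commutes with $H$. Its product with $1(H<\Sigma)$ is thus a projection of norm at most $1/4$, and so it vanishes.
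\end{proof}

\appendix
\section{Auxiliary lemmas}

\begin{lemma}\label{mellin}
Let $|x|\le t/2$ and $\rho\ge1/t$. Let $s$ and $s_0$ be symbols of order $-3/2$ and $0$, supported in $\rho\le\om\le4\rho$. With $Q=(1+|\nu|)^n1(\nu\le t\rho/4)$ we have, for every $n$,
\[
\|Qs_x\|+\|Q\,s_0(k)1(|y|\le t/2)\|\le C_n(t\rho)^{-n}.
\]
Consequently:
\begin{enumerate}
\item[(a)] $\|\g^{-1/2}s'_x\|\le C\rho^{j+1}$ for symbols $s'$ of order $j>-1$ supported in $\om\le\rho$.
\item[(b)] $\|(t\g-\nu)v_x\|\le C|g|/t$, and $\|(t\g-\nu)s'_x\|\le C$ for symbols $s'$ of order $-3/2$ supported in $1/t\le\om\le5$.
\item[(c)] $\|(\g+\si)^{1/2}\g^{-1}s_0(k)1(|y|\le t/2)\|\le C\rho^{-1/2}$ if $\si\le C\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each direction $\hat k$, the spectral representation of $\nu$ sends $s_x$ to a constant multiple of
\[
\int d\om\,\om^{1/2-i\nu}e^{i\om(t-\hat k\cdot x)}s(\om\hat k).
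\]
For $\nu\le t\rho/4$ the derivative of the phase is at least $c(t+|\nu|/\rho)$. Integration by parts gives the first bound. Squaring it and integrating over $|x|\le t/2$ bounds the Hilbert--Schmidt norm of the second operator.

Part (c) follows, since $\g\ge\rho/4$ for $\nu\ge t\rho/4$ and $\g\ge1/t$ everywhere. For (a) and (b) we sum over dyadic shells, noting that $t\g=\nu$ for $\nu\ge1$. The part with $\om\le C/t$ is estimated directly, using $\g\ge1/t$ and $\nu s_x=((t\om_{x/t}-\fa)s)_x$.
\end{proof}

\begin{lemma}\label{maxvel}
For small $g$ and $\Phi\in\mathcal D$ we have $\|1(|X|\ge\beta_0t)e^{-itH}\Phi\|=O(t^{-\infty})$.
\end{lemma}

\begin{proof}
Let $\Phi=\varphi(H)\Psi$ and $H'=H+Cg^2\ge\hf p^2$. Choose $\beta_*<\beta_0$ with $\hf\beta_*^2\ge\Sigma+Cg^2$, and let $\de=\hf(\beta_0-\beta_*)$. Put $\theta=n\log t/t$, $\lambda=i+\theta/\beta_*$ and $r(X)=\min(|X|,\beta_0t)$. The real part of the form $\lambda e^{\theta r}H'e^{-\theta r}$ is at least $-\theta\beta_*/2-C\theta^3$. Hence
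\[
\|e^{\theta r}e^{-t\lambda H'}e^{-\theta r}\|\le Ce^{\theta\beta_*t/2}.
\]
Now $e^{-itH'}\varphi(H)=e^{-t\lambda H'}\varphi_t(H)$, where $\varphi_t(H)=e^{\theta tH'/\beta_*}\varphi(H)$ has norm at most $Ce^{\theta\beta_*t/2}$. The derivatives of $\varphi_t$ are $O(t^n)$. So the Helffer--Sj\"ostrand formula and the Combes--Thomas bound show that $\varphi_t(H)\Psi$ is $O(t^{-\infty})$ for $|X|\ge\de t$. The norm in question is therefore at most $Ce^{-\theta t(\beta_0-\de-\beta_*)}+O(t^{-\infty})=O(t^{-n\de})$, and $n$ is arbitrary.
\end{proof}

\end{document}
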